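\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\Ag{{\mathcal A}}
\def\Dg{{\mathcal D}}
\def\Fg{{\mathcal F}}
\def\Gg{{\mathcal G}}
\def\Hg{{\mathcal H}}
\def\Kg{{\mathcal K}}
\def\Mg{{\mathcal M}}
\def\Ng{{\mathcal N}}
\def\Pg{{\mathcal P}}
\def\Ug{{\mathcal U}}
\def\Xg{{\mathcal X}}
\def\w{\omega}
\def\Om{\Omega}
\def\ep{\varepsilon}
\def\ph{\varphi}
\def\pa{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\dG{d\Gamma}
\def\one{{\bf 1}}

\title{Existence and uniqueness of the dynamics for Schr\"odinger equations with infinitely many particles}
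\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
We study gases of infinitely many bosons or fermions in $\R^d$ which move in an external potential and interact through a smooth pair potential of finite range. No ultraviolet cutoff is imposed. We prove that the initial value problem has at most one solution whose local particle numbers and momenta have uniformly bounded moments. For superstable interactions we construct the dynamics in every dimension, at every chemical potential and at every temperature, zero included. It is a group of automorphisms of the von Neumann algebra of the infinite volume equilibrium state, it satisfies the KMS or ground state condition, and it obeys a Lieb--Robinson bound with an almost linear light cone. For fermions on the line we construct the dynamics for all initial states with bounded moments, and the potentials may then depend on time and have any sign.
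\end{abstract}

\section{Introduction}

We consider identical spinless particles in $\R^d$, $d\geq1$, which are either bosons or fermions. In units where $\hbar=2m=1$, the Hamiltonian of $n$ such particles with external potential $v$ and pair potential $W$ is
\begin{equation}\label{H}
H(t)=\sum_{j=1}^n\bigl(-\Delta_j+v(t,x_j)\bigr)+\sum_{i<j}W(t,x_i-x_j).
\end{equation}
For each finite $n$, Yajima \cite{Y} proved that the equation $i\pa_t\psi=H(t)\psi$ generates a unique unitary propagator for a very wide class of potentials, and that the propagator preserves regularity. A gas of positive density contains infinitely many particles, and estimates whose constants depend on $n$ say nothing about it. In this paper we prove existence, uniqueness and regularity of the dynamics for the infinite system.

We first review what is known. For classical particles, Lanford \cite{L1} constructed the infinite dynamics on the line for an explicit class of configurations. In all dimensions it exists for almost every configuration with respect to a Gibbs measure \cite{L2,MPP}. For quantum spin systems the local terms of the Hamiltonian are bounded, and the dynamics is controlled by the estimate of Lieb and Robinson \cite{LR}.

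For quantum particles in the continuum, neither the velocities nor the number of particles in a unit ball are bounded, and three approaches have been taken. The first modifies the interaction by an ultraviolet cutoff. For fermions this gives a dynamics on the CAR algebra \cite{NT} and Lieb--Robinson bounds \cite{GNRS,HLS}, with constants that diverge when the cutoff is removed. The second keeps \eqref{H} and constructs the dynamics on an enlarged algebra, one particle number sector at a time \cite{Bu,Si}. It does not give estimates uniform in the particle number. The third takes limits of time dependent correlation functions of Gibbs states \cite{DS}, \cite[\S6.3.4]{BR}, which are known to converge for dilute gases \cite{R2}. It produces a unitary group, but on a Hilbert space that could be larger than the one generated by the observables at time zero. It therefore leaves open whether the present state of the gas determines its future.

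The results closest to ours concern bosons on a lattice, where the one-particle kinetic energy is bounded. Light cones were obtained in \cite{KS,YL}, and the equilibrium dynamics in \cite{DLL}. To our knowledge, the corresponding results for \eqref{H} have not been proved before.

We now state the results precisely.

\begin{assumption}\label{A1}
The functions $v$ and $W$ are real, and they and all their $x$-derivatives are bounded and continuous on $\R\times\R^d$. The function $W(t,\cdot)$ is even and vanishes for $|x|\geq1$.
\end{assumption}

Any finite range can be reduced to $1$ by scaling. Let $\Fg(O)$ be the Bose or Fermi Fock space over $L^2(O)$. We write $a(f)=\int\overline{f(x)}a(x)dx$ for the annihilation operator, $\Phi(f)=a(f)+a^*(f)$ for the field, $\dG$ for second quantization and $N_O$ for the number of particles in $O$.

For bounded open $O$, let $\Ag(O)$ be the von Neumann algebra generated by $e^{i\Phi(f)}$, $f\in L^2(O)$. It is isomorphic to the algebra of all bounded operators on $\Fg(O)$. Put $\Ag=\bigcup_O\Ag(O)$. Observables localized in disjoint sets commute, provided for fermions that one of them is even. Let $\Ug$ be the group generated by $e^{i\Phi(f)}$, $f\in C_0^\infty(\R^d)$, and let $\Gg$ be its linear span. Then $\Gg\cap\Ag(O)$ is strongly dense in $\Ag(O)$. A {\it state} is a positive linear functional $\w$ on $\Ag$, not necessarily normalized, which is given on each $\Ag(O)$ by a trace class operator $\rho_O$.

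Let $B(R)$ be the open ball of radius $R$ about the origin. Put $r=\sqrt d+1$, and $B_z=z+B(r)$, $N_z=N_{B_z}$ for $z\in\Z^d$. Let $q_{k,z}$ be the positive operator in $L^2(B_z)$ whose quadratic form is $\|\cdot\|_{H^k(B_z)}^2$.

\begin{definition}
A state $\w$ is tempered if, for all $k=0,1,\dots$,
\begin{equation}\label{norm}
|\w|_k^2=\sup_z\,\w\bigl((1+N_z)^{2k}+\dG(q_{k,z})\bigr)<\infty .
\end{equation}
\end{definition}

The Fermi sea of any density is an example. Condition \eqref{norm} requires neither translation invariance nor decay of correlations.

To write the equation of motion, take $0\leq\eta\in C_0^\infty(B(\sqrt d))$ whose translates $\eta_z=\eta(\cdot-z)$ add up to $1$. Let $b_z$ be the Friedrichs extension of $-\nabla\cdot\eta_z\nabla$ in $L^2(B_z)$. Then \eqref{H} is the sum over $z$ of
\begin{gather*}
H_z(t)=\dG(b_z)+V_z(t),\\
V_z(t)=\sum_i\eta_z(x_i)\Bigl(v(t,x_i)+\frac12\sum_{j\neq i}W(t,x_i-x_j)\Bigr).
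\end{gather*}
For $\lambda\geq1$ we define
\begin{equation}\label{trunc}
H_z^\lambda(t)=\bigl\{\dG\bigl(b_z\one(b_z\leq\lambda)\bigr)+V_z(t)\bigr\}\one(N_z\leq\lambda).
\end{equation}
This is an even selfadjoint element of $\Ag(B_z)$, norm continuous in $t$, and $\|H_z^\lambda(t)\|\leq C\lambda^2$. For tempered $\w$ and $A\in\Ag$ we set
\[
\w([H(t),A])=\sum_z\lim_{\lambda\to\infty}\w([H_z^\lambda(t),A]).
\]
The sum is finite and the limits exist by Lemma \ref{cut}. A {\it tempered solution} on an interval $I\ni0$ is a family of states $\w_t$ such that every $|\w_t|_k$ is locally bounded on $I$ and, for every $A\in\Ag$, $\w_t(A)$ is continuous and
\begin{equation}\label{eq}
\w_t(A)=\w_0(A)+i\int_0^t\w_s([H(s),A])\,ds .
\end{equation}
For smooth wave functions of finitely many particles, \eqref{eq} is the Schr\"odinger equation written for expectation values.

Fix $0<\delta<1$. For $R\geq1$ let $U^R(t,s)$ be the propagator of the bounded Hamiltonian
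\[
H^R(t)=\sum_{|z|\leq R}H_z^\lambda(t),\qquad\lambda=R^{\delta/3},
\]
and put $\tau_t^R(A)=U^R(t,0)^*AU^R(t,0)$. Note that $U^R(t,s)\in\Ag(B(R+r))$.

\begin{theorem}\label{T1}
Suppose that Assumption \ref{A1} holds. For every $m$ there exist $k$ and $C$ such that every tempered solution on $I$ satisfies
\begin{equation}\label{main}
|\w_t(A)-\w_0(\tau_t^R(A))|\leq CR^{-m}\|A\|\sup_{s\in[0,t]}|\w_s|_k^2
\end{equation}
for $R\geq1$, $A\in\Ag(B(R/2))$ and $t\in I$ with $|t|\leq R^{1-\delta}$. In particular, a tempered solution is uniquely determined by its initial value.
\end{theorem}

For existence near equilibrium we use Ruelle's superstability condition \cite{R1}. Let $Q_y=y+[0,1)^d$, $y\in\Z^d$.

\begin{assumption}\label{A2}
The potentials $v$ and $W$ are independent of $t$. There are $c,C>0$ such that, for all $n$ and $x_1,\dots,x_n\in\R^d$,
\[
\sum_{i<j}W(x_i-x_j)\geq c\sum_y\bigl(\#\{i\colon x_i\in Q_y\}\bigr)^2-Cn .
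\]
\end{assumption}

This holds if $W\geq0$ and $W(0)>0$, and it persists when a function of positive type is added to $W$. The chemical potential is included in $v$ and is arbitrary.

For large integers $\ell$ let $\T_\ell=\R^d/\ell\Z^d$. Let $v_\ell$ be any real functions on $\T_\ell$ which agree with $v$ on $B(\ell/4)$ and whose derivatives of each order $\geq0$ are bounded uniformly in $\ell$. Let $H_\ell$ be the operator \eqref{H} on $\Fg(\T_\ell)$ with $v_\ell$ and the periodized $W$, and put $\alpha_t^\ell(A)=e^{itH_\ell}Ae^{-itH_\ell}$. Fix $0<\beta\leq\infty$. If $\beta<\infty$, let $\w_\ell$ be the normalized Gibbs state of $H_\ell$ at inverse temperature $\beta$. If $\beta=\infty$, let it be any normalized ground state, pure or mixed. We write $\sigma_x$ for translation by $x$.

\begin{theorem}\label{T2}
Suppose that Assumptions \ref{A1} and \ref{A2} hold. Every sequence $\ell\to\infty$ has a subsequence along which $\w_\ell$ converges, in norm on each $\Ag(O)$, to a tempered state. Let $\w$ be any such limit, $(\Hg_\w,\pi,\Om_\w)$ its GNS representation and $\Mg=\pi(\Ag)''$. Then there is a strongly continuous unitary group $U(t)$ on $\Hg_\w$ which fixes $\Om_\w$ and has the following properties.
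\begin{enumerate}
\item[{\rm(1)}] The maps $\alpha_t=U(t)\cdot U(t)^*$ are automorphisms of $\Mg$, and $\pi(\tau_t^R(A))$ converges strongly to $\alpha_t(\pi(A))$ as $R\to\infty$ for every $A\in\Ag$.
\item[{\rm(2)}] Along the same subsequence, for all $A_j\in\Ag$ and $t_j\in\R$,
\[
\w_\ell\bigl(\alpha^\ell_{t_1}(A_1)\cdots\alpha^\ell_{t_n}(A_n)\bigr)\to
\bigl\la\Om_\w,\alpha_{t_1}(\pi(A_1))\cdots\alpha_{t_n}(\pi(A_n))\Om_\w\bigr\ra .
\]
\item[{\rm(3)}] If $\beta<\infty$, then $\Om_\w$ defines a $\beta$-KMS state of $(\Mg,\alpha_t)$. If $\beta=\infty$, then $U(t)=e^{itL_\w}$ with $L_\w\geq0$.
\item[{\rm(4)}] For $\Psi$ in the dense subspace $\pi(\Gg)\Om_\w$, the states $A\mapsto\la\Psi,\alpha_t(\pi(A))\Psi\ra$ form a tempered solution on $\R$. Their norms \eqref{norm} are bounded uniformly in $t\in\R$.
\item[{\rm(5)}] For $A,A'\in\Gg$ and every $m$ there is $C$ such that
\[
\bigl\|[\alpha_t(\pi(A)),\pi(\sigma_xA')]\Om_\w\bigr\|\leq C|x|^{-m},\qquad|t|\leq|x|^{1-\delta}.
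\]
For fermions we assume here that one of $A,A'$ is even, or that both are odd and the bracket is the anticommutator.
\end{enumerate}
\end{theorem}

\begin{remark}
The approximations $\tau_t^R$ do not depend on the state. Thus (1) and (2) say that the observables at time $t$ are determined by those at time zero, by one rule for all temperatures and all the limit states. We assume no smallness, no clustering and no absence of phase transitions.
\end{remark}

The next theorem concerns states arbitrarily far from equilibrium. It is a quantum counterpart of \cite{L1}. It needs no stability condition and no time derivatives of the potentials.

\begin{theorem}\label{T3}
Suppose that $d=1$, that the particles are fermions and that Assumption \ref{A1} holds. Then every tempered state is the initial value of exactly one tempered solution on $\R$.
\end{theorem}

\begin{remark}
The smoothness of $v$ and $W$ is used to obtain high moments of the momentum, so the singular potentials allowed for finite $n$ in \cite{Y} are not covered. For bosons, and for fermions with $d\geq2$, we prove uniqueness for all tempered initial states but existence only for those in Theorem \ref{T2}.
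\end{remark}

The paper is organized as follows. In Sec.~2 we estimate the error of the truncation \eqref{trunc} and record a Lieb--Robinson bound for $H^R$. Theorem \ref{T1} follows in Sec.~3. The idea of truncating at a level that grows slowly with the distance comes from the classical theory and from lattice bosons \cite{L2,MPP,KS,DLL}. We arrange the comparison so that moments are needed only along the true evolution, never along the truncated one.

The main work is to bound these moments independently of the volume. In Sec.~4 we do so for excitations of equilibrium, by showing that $x\mapsto a(x)\psi$ satisfies an elliptic equation, and prove Theorem \ref{T2}. In Sec.~5 we obtain the bounds from the Pauli principle and prove Theorem \ref{T3}.

Inner products are antilinear in the first argument and $\la x\ra=(1+|x|^2)^{1/2}$. The letters $c,C$ denote positive constants which may change from line to line, and $[0,t]$ means $[t,0]$ if $t<0$.

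\section{Preliminaries}

\subsection{Estimates in Fock space}

We work with vectors $\psi\in\Fg(D)\otimes\Kg$, where $D$ is a large ball, a torus or the whole space, and $\Kg$ is an auxiliary Hilbert space. The restriction of a state to a ball $D$ is represented by such a vector, namely the Hilbert--Schmidt operator $\rho_D^{1/2}$. We write $a\psi$ for the function $x\mapsto a(x)\psi$, whose $(n-1)$-particle component is $\sqrt n\,\psi_n(x,\cdot)$. Then \eqref{norm} becomes
\[
|\psi|_k^2=\sup_{B_z\subset D}\bigl(\|(1+N_z)^k\psi\|^2+\|a\psi\|^2_{H^k(B_z)}\bigr).
\]
We shall use three elementary facts:
\begin{gather}
\|(1+N_O)^sa\psi\|_{L^2(O)}\leq\|N_O^{s+1/2}\psi\|,\qquad s\geq-1/2,\label{F1}\\
\Bigl\|\int_Oa^*(x)F(x)dx\Bigr\|\leq\|(1+N_O)^{1/2}F\|_{L^2(O)},\label{F2}\\
\|MF\|_{H^j}\leq C\bigl(\|F\|_{H^{j+1}}+\|M^{j+1}F\|_{L^2}\bigr).\label{F3}
\end{gather}
In \eqref{F3}, $F$ is a vector valued function on a Euclidean space or a torus, and $M\geq0$ is a selfadjoint operator acting on its values. The first fact follows from $(1+N_O)a(x)=a(x)N_O$ for $x\in O$. The second is dual to the case $s=-1/2$. The third follows from $M\la\xi\ra^j\leq\la\xi\ra^{j+1}+M^{j+1}$.

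Covering $O$ by balls $B_z$ and combining \eqref{F1} and \eqref{F3}, we obtain for $\zeta\in C_0^\infty(O)$
\begin{equation}\label{F4}
\|(1+N_O)^s\zeta a\psi\|_{H^j}\leq C|\psi|_k,\qquad k=k(s,j).
\end{equation}
Here $C$ depends on $O$ and $\zeta$ only through the diameter of $O$ and bounds for the derivatives of $\zeta$.

The operators in \eqref{norm} are positive and affiliated with local algebras. Hence $|\w|_k$ is lower semicontinuous under convergence of states on $\Ag$.

\begin{lemma}\label{cut}
For every $m\geq1$ there exist $k$ and $C$ such that, if $|\psi|_k<\infty$, then $H_z(t)\psi=\lim_{\lambda\to\infty}H_z^\lambda(t)\psi$ exists and
\[
\|(H_z(t)-H_z^\lambda(t))\psi\|\leq C\lambda^{-m}|\psi|_k
\]
for all $z$, $t$ and $\lambda\geq1$.
\end{lemma}

\begin{proof}
Write $b=b_z$. The difference in question is
\[
\dG\bigl(b\one(b>\lambda)\bigr)\psi+\bigl\{\dG(b\one(b\leq\lambda))+V_z(t)\bigr\}\one(N_z>\lambda)\psi .
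\]
Since $|V_z|\leq CN_z^2$, the second term has norm at most $C\lambda^{-m}\|N_z^{m+2}\psi\|$.

Take $\zeta\in C_0^\infty(B_z)$ equal to $1$ near the support of $\eta_z$. Functions vanishing near that support lie in the kernel of $b$. Hence $\|b^jf\|\leq C\|\zeta f\|_{H^{2j}}$ for $j\geq1$. For a one-particle operator $h$ we have $\dG(h)\psi=\int a^*(x)(ha\psi)(x)dx$. Thus \eqref{F2} bounds the first term by
\[
\lambda^{-m}\|(1+N_z)^{1/2}b^{m+1}a\psi\|_{L^2(B_z)}
\leq C\lambda^{-m}\|(1+N_z)^{1/2}\zeta a\psi\|_{H^{2m+2}},
\]
and \eqref{F4} applies. The same estimates for $H_z^{\lambda'}-H_z^\lambda$, $\lambda'>\lambda$, give the existence of the limit.
\end{proof}

By the Schwarz inequality, the lemma implies for all $A\in\Ag$ that
\begin{equation}\label{cut2}
|\w([H_z(t)-H_z^\lambda(t),A])|\leq C\lambda^{-m}\|A\|\,|\w|_k^2 .
\end{equation}
No regularity of $A$ is required here.

\subsection{Lieb--Robinson bound}

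The following is the usual argument for bounded interactions \cite{LR,NS}. We include it to exhibit the dependence on $\lambda$.

\begin{lemma}\label{LRlem}
Let $A\in\Ag(B(R/2))$, $|t|\leq R^{1-\delta}$ and $A(s)=U^R(t,s)^*AU^R(t,s)$. If $|z|>R$ and $X\in\Ag(B_z)$ is even, then
\[
\|[X,A(s)]\|\leq Ce^{-cR}\|X\|\|A\|,\qquad s\in[0,t].
\]
\end{lemma}

\begin{proof}
We may assume that $R$ is large. For any $z$ let $g_z(s)$ be the supremum of $\|[X,A(s)]\|$ over even $X\in\Ag(B_z)$ with $\|X\|\leq1$. Split $H^R=H'+H''$, where $H''$ consists of the terms $H_y^\lambda$ with $|y-z|<2r$. Since $\dot A(s)=-i[H^R(s),A(s)]$ and $H'$ commutes with $X$,
\[
\frac d{ds}[X,A(s)]=-i[H',[X,A(s)]]-i[X,[H'',A(s)]].
\]
The first term generates a norm preserving evolution. Therefore
\[
g_z(s)\leq g_z(t)+C\lambda^2\sum_{|y-z|<2r}\Bigl|\int_s^tg_y(s')ds'\Bigr| .
\]
We have $g_y\leq2\|A\|$, and $g_y(t)=0$ if $|y|\geq R/2+r$. Starting from $|z|>R$, we may iterate $n=\lfloor R/(8r)\rfloor$ times without meeting a nonzero $g_y(t)$. This gives $g_z(s)\leq2\|A\|(C\lambda^2|t|)^n/n!$. Since $\lambda^2|t|\leq R^{1-\delta/3}$, this is at most $2\|A\|e^{-n}$ for large $R$.
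\end{proof}

\section{Proof of Theorem \ref{T1}}

By \eqref{cut2}, the integrand in \eqref{eq} is a locally uniform limit of continuous functions. Hence $\w_s(A)$ is $C^1$ for each $A\in\Ag$.

Let $A(s)$ be as in Lemma \ref{LRlem}. It is a norm $C^1$ function with values in $\Ag(B(R+r))$, and $A(t)=A$, $A(0)=\tau_t^R(A)$. The terms of $H$ with $|z|>R+2r$ commute with it. Thus
\begin{align*}
\frac d{ds}\w_s(A(s))={}&i\sum_{|z|\leq R+2r}\w_s([H_z(s)-H_z^\lambda(s),A(s)])\\
&+i\sum_{R<|z|\leq R+2r}\w_s([H_z^\lambda(s),A(s)]).
\end{align*}
We apply \eqref{cut2} with an exponent $m'$ to the first sum and Lemma \ref{LRlem} to the second. The right side is then bounded by
\[
CR^d\bigl(\lambda^{-m'}+\lambda^2e^{-cR}\bigr)\|A\|\,|\w_s|_k^2 .
\]
Choosing $m'\geq3(m+d+1)/\delta$ and integrating over $[0,t]$, we obtain \eqref{main}. Letting $R\to\infty$ gives $\w_t(A)=\lim\w_0(\tau_t^R(A))$, which proves uniqueness. \qed

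\begin{remark}\label{torus}
The proof involves the potentials only on $B(R+3r)$. Hence \eqref{main} also holds, with the same constants, for solutions on $\T_\ell$ when $\ell>4(R+3r)$. The balls and $H^R$ may also be centered at any point of $\Z^d$.
\end{remark}

\section{Proof of Theorem \ref{T2}}

In this section $\ell$ is sufficiently large and all constants are independent of $\ell$. Until subsection 4.3 we write $H$ and $v$ for $H_\ell$ and $v_\ell$.

\subsection{Moment estimates near equilibrium}

Assumption \ref{A2} carries over to the torus: repeat a configuration over $p^d$ periods, divide by $p^d$ and let $p\to\infty$. Next replace each $x_i$ by $\lfloor pw_i\rfloor$ copies, divide by $p^2$ and let $p\to\infty$. This gives, for all weights $w_i\geq0$,
\begin{equation}\label{ss}
\sum_{i,j}w_iw_jW(x_i-x_j)\geq c\sum_y\Bigl(\sum_{x_i\in Q_y}w_i\Bigr)^2 .
\end{equation}
In particular $H\geq\dG(-\Delta)+c\ell^{-d}N^2-CN$, where $N$ is the total particle number. So $H$ has discrete spectrum and the Gibbs state exists.

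Let $\rho$ be the density matrix of $\w_\ell$ and $\Om=\rho^{1/2}$. Operators act on the Hilbert--Schmidt class by left multiplication, and we put
\[
L\psi=H\psi-\psi H .
\]
Then $e^{itL}Y\Om=\alpha_t^\ell(Y)\Om$ for bounded $Y$. We fix a common eigenbasis of $H$ and $\rho$, with eigenvalues $E_\mu$ and $\rho_\mu$.

Let $\Dg$ be the space of $\psi$ such that $H^j\psi H^k$ is Hilbert--Schmidt for all $j,k$. The potential in the $n$-particle sector has norm $O(n^2)$ on each Sobolev space, and $N$ is dominated by $H$. So the left factor $H^j$ may be replaced by $(N+\dG(-\Delta))^j$. It follows that $a\psi$ is smooth for $\psi\in\Dg$, and that $\Dg$ is invariant under $\Ug$ and under the polynomials in $a,a^*$ used below. We use these facts only to justify computations at fixed $\ell$.

For $\psi\in\Dg$ the function $u=a\psi$ satisfies the pull-through formula
\begin{equation}\label{pull}
(L-\Delta_x+v(x)+W_x)u=aL\psi,\qquad W_x=\sum_jW(x-x_j).
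\end{equation}
It is obtained by separating the terms of \eqref{H} that involve the first particle.

For $E\geq1$ let $\Xg(E)$ be the set of operators $X$ with $\|X\|\leq1$ whose matrix elements $X_{\mu\nu}$ vanish when $|E_\mu-E_\nu|>E$. It contains the identity, and $\Xg(E)\Om$ is a bounded subset of $\Dg$. For $\theta\in C_0^\infty(\R)$ and bounded $Y$, the operator with matrix elements $\theta((E_\mu-E_\nu)/E)Y_{\mu\nu}$ is an integral of $\alpha_t^\ell(Y)$ against a function whose $L^1$ norm is independent of $E$. Its norm is therefore at most $C_\theta\|Y\|$. Taking $\theta(\xi)=\xi$ on $[-1,1]$, we find
\begin{equation}\label{bern}
L\,\Xg(E)\Om\subset CE\,\Xg(E)\Om .
\end{equation}

At positive temperature $L$ is not bounded below. The next lemma shows that \eqref{pull} can nevertheless be treated as an elliptic equation. It is a variant of the energy--entropy inequalities for Gibbs states, see \cite[\S5.3.1]{BR}.

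\begin{lemma}\label{pos}
Let $\zeta\in C^\infty(\T_\ell)$ be real, $\Ng=\dG(\zeta^2)$, and let $G$ be a real polynomial in $\Ng$. For $X\in\Xg(E)$ and a multi-index $\gamma$, the function $\ph=\pa_x^\gamma(\zeta GaX\Om)$ satisfies
\[
\la\ph,(L-\Delta_x)\ph\ra\geq\tfrac12\|\nabla_x\ph\|^2
-C_\gamma\bigl(\|\zeta\|_{L^2}^2\|G\Om\|^2+\|\Ng^{1/2}G\Om\|^2\bigr).
\]
\end{lemma}

\begin{proof}
If $\beta=\infty$, then $L\geq0$ on vectors of the form $Y\Om$ and the claim is clear. Let $\beta<\infty$ and $s\geq0$. If $e=E_\nu-E_\mu>s$, then
\[
(e-s)\rho_\nu=(e-s)\exp(-\beta e)\rho_\mu\leq\beta^{-1}\exp(-\beta s)\rho_\mu .
\]
Consequently
\begin{equation}\label{ee}
\la Y\Om,(L+s)Y\Om\ra=\sum_{\mu,\nu}(E_\mu-E_\nu+s)|Y_{\mu\nu}|^2\rho_\nu
\geq-\beta^{-1}e^{-\beta s}\|Y^*\Om\|^2 .
\end{equation}
Let $e_p=\ell^{-d/2}e^{ip\cdot x}$, $p\in(2\pi/\ell)\Z^d$. The Fourier coefficients of $\ph$ are $Y_p\Om$, where $Y_p=(ip)^\gamma Ga(\zeta e_p)X$. For either statistics,
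\begin{align*}
\|Y_p^*\Om\|^2&\leq|p|^{2|\gamma|}\|a^*(\zeta e_p)G\Om\|^2\\
&\leq|p|^{2|\gamma|}\bigl(\ell^{-d}\|\zeta\|_{L^2}^2\|G\Om\|^2+\|a(\zeta e_p)G\Om\|^2\bigr).
\end{align*}
Apply \eqref{ee} to $Y_p$ with $s=|p|^2/2$ and sum over $p$. The function $|p|^{2|\gamma|}e^{-\beta|p|^2/2}$ is bounded, its sum over $p$ is $O(\ell^d)$, and $\sum_p\|a(\zeta e_p)G\Om\|^2=\|\Ng^{1/2}G\Om\|^2$. The lemma follows.
\end{proof}

We first bound the local particle numbers. For equilibrium states themselves, bounds of this kind go back to Ruelle \cite{R1} for classical particles and to Park \cite{P} for bosons.

\begin{lemma}\label{num}
For all $k$, $z$ and $X\in\Xg(E)$ we have $\|(1+N_z)^kX\Om\|\leq C_kE^k$.
\end{lemma}

\begin{proof}
For a small $\ep>0$, to be fixed in terms of $W$, define $\zeta>0$ by
\[
\zeta(x)^2=c_\ep\sum_{y\in\ell\Z^d}e^{-2\ep\la x-z-y\ra},
\]
where $c_\ep$ is chosen independently of $\ell$ so that $\zeta\leq1$. Then $|\nabla\zeta|\leq\ep\zeta$, $\|\zeta\|_{L^2}\leq C$ and $N_z\leq C\Ng$. Put
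\[
n_j=\sup_{X\in\Xg(E)}\|(1+\Ng)^jX\Om\|<\infty,\qquad G=(1+k/\ep+\Ng)^k .
\]
Let $\psi=X\Om$, $u=a\psi$ and $\ph=\zeta Gu$. The localization formula for the Laplacian in all the variables $x,x_1,x_2,\dots$ reads
\[
{\rm Re}\,\la\zeta^2G^2u,(L-\Delta_x)u\ra=\la\ph,(L-\Delta_x)\ph\ra-\bigl\||\nabla(\zeta G)|u\bigr\|^2 .
\]
Since $\sum_j|\nabla_j\Ng|^2\leq4\Ng$, we have $|\nabla(\zeta G)|\leq C_k\zeta G$. Moreover $\|\ph\|\leq\|\Ng^{1/2}G\psi\|\leq C_kn_{k+1/2}$, and $\|\zeta GaL\psi\|\leq C_kEn_{k+1/2}$ by \eqref{bern}. We take the inner product of \eqref{pull} with $\zeta^2G^2u$ and use Lemma \ref{pos} with $\gamma=0$. This gives
\begin{equation}\label{up}
\la\ph,W_x\ph\ra\leq C_kE\,n_{k+1/2}^2 .
\end{equation}

The left side is the expectation in $\psi$ of the function
\[
S=\sum_{i\neq j}\zeta_i^2G_i^2W(x_i-x_j),\qquad\zeta_i=\zeta(x_i),\quad G_i=(1+k/\ep+\Ng-\zeta_i^2)^k .
\]
We have $1-2\ep\leq G_i^2/G^2\leq1$, and $e^{-\ep}\leq\zeta_i/\zeta_j\leq e^\ep$ when $|x_i-x_j|\leq1$. Hence
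\[
S\geq G^2\Bigl(\sum_{i,j}\zeta_i\zeta_jW(x_i-x_j)-C\ep\sum_{|x_i-x_j|\leq1}\zeta_i\zeta_j-C\Ng\Bigr),
\]
with $C$ independent of $\ep$ and $k$. Let $m_y=\sum_{x_i\in Q_y}\zeta_i$. The first sum is at least $c\sum m_y^2$ by \eqref{ss}, and the second is at most $C\sum m_y^2$. We fix $\ep$ so small that the first dominates. By the Schwarz inequality,
\[
\Ng^2\leq\Bigl(\sum_ym_y\sup_{Q_y}\zeta\Bigr)^2\leq C\sum_ym_y^2 .
\]
Thus $S\geq G^2(c\Ng^2-C\Ng)$. Inserting this in \eqref{up} and taking the supremum over $X$, we obtain
\[
n_{k+1}^2\leq C_kE\,n_{k+1/2}^2\leq C_kE\,n_kn_{k+1}.
\]
As $n_0\leq1$, the lemma follows by induction.
\end{proof}

\begin{lemma}\label{der}
For all $k$ and $X\in\Xg(E)$ we have $|X\Om|_k\leq C_kE^{k+1}$.
\end{lemma}

\begin{proof}
Let $s_j<\infty$ be the supremum of $\|aX\Om\|_{H^j(B_z)}$ over $z$ and $X\in\Xg(E)$. By Lemma \ref{num}, $s_0^2\leq CE$, and it suffices to show that $s_j\leq C_jE^{j+1}$.

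Let $\zeta$ be a translate of a fixed cutoff function, with $\zeta=1$ on $B_z$, and let $O$ be a ball containing the $1$-neighborhood of its support. Let $u=aX\Om$ and $\ph=\pa^\gamma(\zeta u)$, $|\gamma|=j$. By \e\-qua\-tion \eqref{pull},
\[
(L-\Delta_x)\ph=\pa^\gamma\bigl(\zeta aLX\Om-[\Delta_x,\zeta]u-(v+W_x)\zeta u\bigr).
\]
The first two terms on the right have norms at most $CEs_j$ and $Cs_{j+1}$. On the support of $\zeta$, each $x$-derivative of $v+W_x$ is a function bounded by $C(1+N_O)$. So by \eqref{F3}, \eqref{F1} and Lemma \ref{num}, the norm of the third term is at most
\[
C\|(1+N_O)\zeta u\|_{H^j}\leq C\bigl(s_{j+1}+\|N_O^{j+3/2}X\Om\|\bigr)\leq C(s_{j+1}+E^{j+2}).
\]
Since $\|\ph\|\leq Cs_j$, Lemma \ref{pos} with $G=1$ now yields
\[
s_{j+1}^2\leq Cs_j\bigl(s_{j+1}+Es_j+E^{j+2}\bigr)+CE .
\]
Hence $s_j\leq CE^{j+1}$ implies $s_{j+1}\leq CE^{j+2}$.
\end{proof}

We next remove the restriction on the energy transfer.

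\begin{lemma}\label{LP}
For all $j,k$ there exist $n$ and $C$ such that
\[
|L^jY\Om|_k\leq C(1+\|L^nY\Om\|)
\]
whenever $\|Y\|\leq1$ and $Y\Om\in\Dg$.
\end{lemma}

\begin{proof}
Using a smooth dyadic partition of unity in $L$, write $L^jY\Om=\sum\psi_E$ with $E=1,2,4,\dots$. By the observation preceding \eqref{bern}, $\psi_E\in CE^j\Xg(2E)\Om$. Thus
\[
|\psi_E|_{2k+1}\leq CE^{j+2k+2},\qquad\|\psi_E\|\leq CE^{j-n}(1+\|L^nY\Om\|).
\]
For every $\psi$ we have $|\psi|_k\leq C|\psi|_{2k+1}^{3/4}\|\psi\|^{1/4}$. Indeed, with $\zeta$ and $O$ as in the last proof,
\begin{gather*}
\|(1+N_z)^k\psi\|^2\leq\|(1+N_z)^{2k}\psi\|\|\psi\|,\\
\|\zeta a\psi\|_{H^k}^2\leq C\|\zeta a\psi\|_{H^{2k}}\|\zeta a\psi\|_{L^2},\qquad
\|\zeta a\psi\|_{L^2}^2\leq C\|N_O\psi\|\|\psi\| .
\end{gather*}
For $n$ large, the resulting bounds for $|\psi_E|_k$ are summable over $E$.
\end{proof}

\subsection{Products of time evolved observables}

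\begin{lemma}\label{wick}
Let $A=e^{i\Phi(f)}$ with $f\in C_0^\infty(\R^d)$. For each $j$ there exist $k$ and $C$ such that the $j$-fold commutator of $H$ with $A$ satisfies
\[
\|{\rm ad}_H^j(A)\psi\|\leq C|\psi|_k,\qquad\psi\in\Dg .
\]
The same constants serve for all translates of $f$.
\end{lemma}

\begin{proof}
Let $\Pg$ be the linear span of the identity and the operators
\[
P=\int K(x,y,w)\,a^*(x)a^*(y)\,\pa_{y,w}^\gamma\{a(y)a(w)\}\,dx\,dy\,dw,\qquad K\in C_0^\infty .
\]
Here $x,y,w$ are tuples of $n_1,n_2,n_3\geq0$ points, $a^*(x)=a^*(x_1)\cdots a^*(x_{n_1})$, and similarly for the other factors. Thus each point carries at most one creator and at most one annihilator, and only annihilators are differentiated.

We claim that $\Pg$ is an algebra. When a product is put in normal order, each contraction identifies an annihilated point of the left factor with a created point of the right factor. The derivatives of the delta function then fall on the kernel and the annihilator of the right factor. The merged point again carries at most one creator and one annihilator, and we integrate it out if it carries neither. This proves the claim.

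The operator $H$ has the same form, with kernels $1$, $v(y_1)$ and $W(y_1-y_2)$ up to constant factors. In $[H,P]$ the terms without contractions cancel. The other terms have compactly supported kernels because $W$ has finite range. Hence $[H,\Pg]\subset\Pg$.

For fermions $\Phi(f)^2=\|f\|^2$, so $A\in\Pg$ and ${\rm ad}_H^j(A)\in\Pg$. For bosons $A^*a(x)A=a(x)+if(x)$, so $A^*HA-H\in\Pg$. The identity
\[
[H,AP]=A\{(A^*HA-H)P+[H,P]\}
\]
then gives ${\rm ad}_H^j(A)\in A\Pg$.

It remains to estimate $\|P\psi\|$. Take $\zeta\in C_0^\infty(O)$ equal to $1$ near all points occurring in the support of $K$, and let $F=\zeta^{\otimes n}a(y)a(w)\psi$ with $n=n_2+n_3$. By \eqref{F2} in the variables $x,y$ and the Schwarz inequality in $w$, followed by \eqref{F3},
\[
\|P\psi\|\leq C\|(1+N_O)^{n_1+n_2}F\|_{H^{|\gamma|}}
\leq C\bigl(\|F\|_{H^{|\gamma|+1}}+\|(1+N_O)^sF\|_{L^2}\bigr)
\]
for some $s$. The last term is at most $C|\psi|_k$ by repeated use of \eqref{F1}. If $n=0$, then $F=\psi$ and we are done. Otherwise we use $\la\xi\ra^{|\gamma|+1}\leq C\sum_i\la\xi_i\ra^{|\gamma|+1}$ to put all derivatives in the first term on one point, and integrate over the other points by \eqref{F1}. The result is at most $C\|(1+N_O)^n\zeta a\psi\|_{H^{|\gamma|+1}}$, to which \eqref{F4} applies.

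The constants depend only on diameters of supports and on bounds for derivatives of $f$, $v$ and $W$. This proves the last assertion.
\end{proof}

A {\it word} $Y$ is a finite sequence of pairs $(A_j,t_j)\in\Ug\times\R$. With it we associate the unitary operators
\[
Y_\ell=\alpha_{t_1}^\ell(A_1)\cdots\alpha_{t_n}^\ell(A_n),\qquad
Y^R=\tau_{t_1}^R(A_1)\cdots\tau_{t_n}^R(A_n).
\]
We extend this notation linearly to finite combinations of words.

\begin{proposition}\label{words}
For every word and every $k$, $\|L^kY_\ell\Om\|+|Y_\ell\Om|_k\leq C$. The constant is independent of $\ell$, of the times $t_j$ and of translations of the $A_j$.
\end{proposition}

\begin{proof}
We may assume that each $A_j$ is of the form $e^{i\Phi(f_j)}$. By Lemma \ref{LP} it suffices to bound $\|L^kY_\ell\Om\|$ for all $k$. We use induction on $n$, starting from $L\Om=0$. We have $Y_\ell\Om=e^{it_1L}A_1Z_\ell\Om$, where $Z$ is a shorter word with times $t_j-t_1$, and
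\[
L^kA_1Z_\ell\Om=\sum_{j=0}^k\binom kj{\rm ad}_H^j(A_1)L^{k-j}Z_\ell\Om .
\]
Each term is bounded by Lemmas \ref{wick} and \ref{LP} and the induction hypothesis.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{T2}}

We now write $\Om_\ell$ for $\Om$. By Lemma \ref{der}, $|\w_\ell|_k\leq C_k$. For a ball $O$, let $\Delta_O$ be the Neumann Laplacian. The operator $\dG(1-\Delta_O)$ on $\Fg(O)$ has compact resolvent, and its expectation in $\w_\ell$ is bounded. Hence the density matrices of $\w_\ell$ on $\Fg(O)$ are precompact in trace norm. A diagonal argument gives the convergent subsequence, and the limit $\w$ is tempered by lower semicontinuity.

From now on $\ell$ runs through this subsequence. Since $\w$ is normal on each $\Ag(O)$, so is $\pi$. Therefore $\Mg=\pi(\Gg)''$, and $\pi(\Gg)\Om_\w$ is dense in $\Hg_\w$.

\paragraph{Approximation uniformly in the volume.}
Let $\psi=Y_\ell\Om_\ell$ for a combination of words $Y$. The states defined by the vectors $e^{-isL}\psi$ solve \eqref{eq} on the torus. These vectors come from the same words with shifted times, so Proposition \ref{words} bounds their norms $|\cdot|_k$ uniformly in $s$ and $\ell$. By Remark \ref{torus} and polarization, for combinations of words $Y,Z$ and every $m$,
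\begin{equation}\label{weak}
\bigl|\la Z_\ell\Om_\ell,(\alpha_t^\ell(A)-\tau_t^R(A))Y_\ell\Om_\ell\ra\bigr|\leq CR^{-m}\|A\|
\end{equation}
if $A\in\Ag(B(R/2))$, $|t|\leq R^{1-\delta}$ and $\ell$ is large. Here $C$ has the uniformity stated in Proposition \ref{words}.

For unitary $U,U'$ we have $\|(U-U')\psi\|^2=2\,{\rm Re}\,\la U\psi,(U-U')\psi\ra$. If $A$ also belongs to $\Ug$, we may take $Z_\ell=\alpha_t^\ell(A)Y_\ell$ in \eqref{weak}. As $m$ is arbitrary, we obtain
\begin{equation}\label{strong}
\|(\alpha_t^\ell(A)-\tau_t^R(A))Y_\ell\Om_\ell\|\leq CR^{-m}
\end{equation}
with the same uniformity. Replace the factors of $Y_\ell$ by those of $Y^R$ one at a time, starting from the left. Then \eqref{strong} gives, for large $R$,
\begin{equation}\label{strong2}
\limsup_{\ell\to\infty}\|(Y_\ell-Y^R)\Om_\ell\|\leq CR^{-m}.
\end{equation}

\paragraph{Construction of $U(t)$.}
Let $A\in\Ug$, $A'\in\Gg$, $R'\geq R$ with $R$ large, and $|t|\leq R^{1-\delta}$. Apply \eqref{strong} with $Y_\ell=A'$ for both radii and let $\ell\to\infty$. This yields
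\begin{equation}\label{cauchy}
\bigl\|\pi(\tau_t^{R'}(A)-\tau_t^R(A))\pi(A')\Om_\w\bigr\|\leq CR^{-m},
\end{equation}
uniformly over translates of $A'$. Hence $\pi(\tau_t^R(A))$ converges strongly to an operator $A[t]\in\Mg$, and $A[0]=\pi(A)$. For every word, $\pi(Y^R)$ then converges strongly to $Y_\infty=A_1[t_1]\cdots A_n[t_n]$. By \eqref{strong2},
\begin{equation}\label{green}
\lim_{\ell\to\infty}\la Z_\ell\Om_\ell,Y_\ell\Om_\ell\ra=\la Z_\infty\Om_\w,Y_\infty\Om_\w\ra .
\end{equation}
The left side does not change when all times in $Y$ and $Z$ are shifted by the same amount. Therefore
\[
U(t)A_1[t_1]\cdots A_n[t_n]\Om_\w=A_1[t_1+t]\cdots A_n[t_n+t]\Om_\w
\]
defines a unitary group on $\Hg_\w$ which fixes $\Om_\w$. It is strongly continuous, because $\|(e^{itL}-1)Y_\ell\Om_\ell\|\leq C|t|$ by Proposition \ref{words}. By definition, $U(t)\pi(A)U(t)^*=A[t]\in\Mg$ for $A\in\Ug$. Thus $\alpha_t(\Mg)\subset\Mg$ for all $t\in\R$, and the $\alpha_t$ are automorphisms.

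\paragraph{Proof of (1), (2) and (4).}
For a combination of words $Y$ and $t\in\R$, consider the states
\[
\mu_\ell(A)=\la Y_\ell\Om_\ell,\alpha_t^\ell(A)Y_\ell\Om_\ell\ra,\qquad
\mu(A)=\la Y_\infty\Om_\w,\alpha_t(\pi(A))Y_\infty\Om_\w\ra .
\]
By \eqref{weak} and \eqref{strong2}, for large $\ell$ the restriction of $\mu_\ell$ to $\Ag(B(R/2))$ is within $CR^{-m}$ in norm of $A\mapsto\w_\ell((Y^R)^*\tau_t^R(A)Y^R)$. The latter converges in norm as $\ell\to\infty$. Since $R$ is arbitrary, $\mu_\ell$ converges in norm on each $\Ag(O)$. The limit is normal and agrees with $\mu$ on $\Gg$ by \eqref{green}, so it equals $\mu$. We conclude that
\begin{equation}\label{mu}
\mu_\ell\to\mu\ \text{in norm on each }\Ag(O),\qquad
\mu(A)=\lim_{R\to\infty}\w\bigl((Y^R)^*\tau_t^R(A)Y^R\bigr).
\end{equation}

Take $Y\in\Gg$ in \eqref{mu} and polarize. This shows that $\pi(\tau_t^R(A))\to\alpha_t(\pi(A))$ weakly for all $A\in\Ag$. For unitary $A$ the convergence is then strong, and the unitaries span $\Ag$. This proves (1).

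For $A_j\in\Gg$, statement (2) is \eqref{green}. In general, given $\ep>0$, choose successively $A_n',\dots,A_1'\in\Gg$ so that
\[
\bigl\|\alpha_{t_j}(\pi(A_j-A_j'))\,\alpha_{t_{j+1}}(\pi(A_{j+1}'))\cdots\alpha_{t_n}(\pi(A_n'))\Om_\w\bigr\|<\ep .
\]
By \eqref{mu}, the corresponding norms on $\T_\ell$ are also less than $\ep$ for large $\ell$. Replacing the $A_j$ by the $A_j'$, starting from the right, thus changes each side of (2) by at most $C\ep$, where $C$ depends only on the $\|A_j\|$. This proves (2).

Finally, for $Y\in\Gg$ the states $\mu_\ell$, as functions of $t$, solve \eqref{eq} and satisfy $|\mu_\ell|_k\leq C_k$ uniformly in $t$ and $\ell$. The bounds pass to $\mu$ by lower semicontinuity. The equation passes to $\mu$ by \eqref{mu}, \eqref{cut2} and dominated convergence. This proves (4).

\paragraph{Proof of (3) and (5).}
Let $\beta<\infty$. The KMS condition is equivalent to
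\[
\int g(t)\la\Om_\w,A\alpha_t(A')\Om_\w\ra dt=\int g(t+i\beta)\la\Om_\w,\alpha_t(A')A\Om_\w\ra dt
\]
for all $A,A'\in\Mg$ and all $g$ with $\hat g\in C_0^\infty(\R)$, see \cite[\S5.3.1]{BR}. The corresponding identity holds on $\T_\ell$. By (2) and dominated convergence it holds for $A,A'\in\pi(\Ag)$, and by Kaplansky's density theorem it holds on $\Mg$.

If $\beta=\infty$, then (2) shows that, for $A\in\Ag$, the spectral measure of $L$ in $A\Om_\ell$ converges weakly to that of $L_\w$ in $\pi(A)\Om_\w$. The former is supported in $[0,\infty)$, so $L_\w\geq0$. This proves (3).

By (2), $\alpha_t$ does not depend on $\delta$. For (5) we may therefore use the approximations $\tau_t^R$ defined with $\delta/2$. Let $|x|$ be large and $R=|x|/2$, so that $|x|^{1-\delta}\leq R^{1-\delta/2}$. Then $\tau_t^R(A)$ has the same parity as $A$ and is localized away from $\sigma_xA'$, so their bracket vanishes. Letting $R'\to\infty$ in \eqref{cauchy}, we see that $\alpha_t(\pi(A))-\pi(\tau_t^R(A))$ is $O(R^{-m})$ on both $\Om_\w$ and $\pi(\sigma_xA')\Om_\w$. This proves (5) and completes the proof of Theorem \ref{T2}. \qed

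\section{Proof of Theorem \ref{T3}}

In this section $d=1$, the particles are fermions and $B_z=(z-2,z+2)$.

\subsection{An estimate uniform in the number of particles}

The propagator of \eqref{H} for $n$ particles preserves all Sobolev spaces, since the potential is bounded on them. The next lemma bounds its growth by a constant that does not depend on $n$.

\begin{lemma}\label{1d}
For each $k\geq1$ there is $C_k$, independent of $n$, such that every antisymmetric solution of $i\pa_t\psi=H(t)\psi$ on $\R^n$ satisfies
\[
\|a\psi(t)\|_{H^k(\R)}\leq e^{C_k|t|}\|a\psi(0)\|_{H^k(\R)} .
\]
\end{lemma}

\begin{proof}
The $j$-th eigenvalue of $q_{k,z}$ is at least $cj^{2k}$. By the Pauli principle,
\begin{equation}\label{pauli}
N_z^{2k+1}\leq C_k\,\dG(q_{k,z}).
\end{equation}
By density we may assume that $\psi(0)$ lies in all Sobolev spaces. As in \eqref{pull}, $u=a\psi$ solves
\[
i\pa_tu=(H(t)-\pa_x^2+v+W_x)u,
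\]
where $H(t)$ acts on the other $n-1$ particles. Hence, for $j\leq k$,
\[
\Bigl|\frac d{dt}\|\pa_x^ju\|^2\Bigr|\leq2\|\pa_x^ju\|\,\|[\pa_x^j,v+W_x]u\| .
\]
For $|x-z|\leq1/2$, each $x$-derivative of $v+W_x$ is bounded by $C(1+N_z)$. Let $\zeta_z\in C_0^\infty(B_z)$ be translates of one function, equal to $1$ on these intervals. By \eqref{F3}, \eqref{F1} and \eqref{pauli},
\begin{align*}
\|[\pa_x^j,v+W_x]u\|^2&\leq C\sum_z\|(1+N_z)\zeta_zu\|_{H^{k-1}}^2\\
&\leq C\sum_z\bigl(\|u\|_{H^k(B_z)}^2+\la\psi,N_z^{2k+1}\psi\ra\bigr)\leq C\|u\|_{H^k(\R)}^2 .
\end{align*}
Gronwall's inequality completes the proof.
\end{proof}

\subsection{Passage to the limit}

Uniqueness is contained in Theorem \ref{T1}. To prove existence, let $\w_0$ be tempered and let $|t|\leq T$ with $T$ arbitrary. The constants below may depend on $T$ and $\w_0$.

For $y\in\Z$ and $S=2,4,8,\dots$, put $O=(y-2S,y+2S)$. Take $\chi\in C_0^\infty(O)$ with $0\leq\chi\leq1$, equal to $1$ for $|x-y|\leq S$, and with derivatives bounded independently of $y$ and $S$. The isometry $f\mapsto\chi f\oplus(1-\chi^2)^{1/2}f$ induces an isometry
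\[
J\colon\Fg(O)\to\Fg(\R)\otimes\Fg(O).
\]
This is the usual localization in Fock space, see \cite{Le}. Let $\psi^S=J\rho_O^{1/2}$, where $\rho_O$ represents $\w_0$, and regard all factors but $\Fg(\R)$ as auxiliary. The state defined by $\psi^S$ agrees with $\w_0$ on $\Ag((y-S,y+S))$, and all moments of its particle number are finite. Since $a(x)\psi^S=\chi(x)Ja(x)\rho_O^{1/2}$, we have $\|a\psi^S\|^2_{H^k(\R)}\leq C_kS$.

Evolve each $n$-particle component of $\psi^S$ by the propagator of \eqref{H}, and call the resulting states $\w_t^{y,S}$. By Lemma \ref{1d} and \eqref{pauli},
\begin{equation}\label{vol}
|\w_t^{y,S}|_k^2\leq C_kS\qquad\text{for all }k .
\end{equation}
The particle number is conserved. So by Lemma \ref{1d} and \eqref{F1}--\eqref{F3}, the evolved vector is a strong solution of the Schr\"odinger equation in Fock space, and $\w_t^{y,S}$ solves \eqref{eq}.

The bound \eqref{vol} grows with the volume, but the power of $S$ does not depend on $k$, and so it is absorbed by the factor $R^{-m}$ in \eqref{main}. Apply \eqref{main}, centered at $y$ and with $R=S/2$, to $\w_t^{y,S}$ and to $\w_t^{y,2S}$. For large $S$, both initial states agree with $\w_0$ on the observables $\tau_t^R(A)$. Hence the two states differ by $O(S^{-m})$ in norm on $\Ag((y-S/4,y+S/4))$, for every $m$. Summing over $S$, we see that $\w_t^{y,S}$ converges to a state $\w_t$, and that
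\begin{equation}\label{rate}
|\w_t(A)-\w_t^{y,S}(A)|\leq C_mS^{-m}\|A\|,\qquad A\in\Ag((y-S/4,y+S/4)),
\end{equation}
with $C_m$ independent of $y$. The same comparison with $R=S/4$, applied to $\w_t^{y,S}$ and $\w_t^{y',S}$, shows that the limit does not depend on $y$. Its value at $t=0$ is $\w_0$.

We next show that $\w_t$ is tempered. Let $\zeta\in C_0^\infty((y-\pi,y+\pi))$ be a translate of a fixed function, equal to $1$ on $B_y$. Put $A_p=a^*(\zeta e^{ipx})a(\zeta e^{ipx})$ for $p\in\Z$. These operators are uniformly bounded, because the particles are fermions. By Parseval's identity and \eqref{vol}, $\w_t^{y,S}(A_p)\leq C_kS\la p\ra^{-2k}$. Choose $S\geq16$ comparable to $\la p\ra$. Then \eqref{rate} gives
\[
\w_t(A_p)\leq C_m\la p\ra^{-m}\qquad\text{for all }m,
\]
uniformly in $y$ and $|t|\leq T$. By Parseval's identity again, $\w_t(\dG(q_{k,y}))\leq C_k$. Together with \eqref{pauli}, this shows that $|\w_t|_k\leq C_k$.

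It remains to verify \eqref{eq}. Fix $z$ and $A\in\Ag$, and take $\lambda=S$. By \eqref{cut2}, \eqref{vol}, \eqref{rate} and the bound just proved,
\[
\bigl|\w_t([H_z(t),A])-\w_t^{0,S}([H_z(t),A])\bigr|\leq C_m(S^{1-m}+S^{2-m})\|A\|
\]
for large $S$, uniformly in $|t|\leq T$. Letting $S\to\infty$ in \eqref{eq} for $\w_t^{0,S}$, we conclude that $\w_t$ is a tempered solution. \qed

\end{document}
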